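\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}[thm]{Assumptions}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{intro-rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ppb}{{\overline{\mathfrak{p}}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\ac}{{\rm ac}}
\newcommand{\wt}{{\rm wt}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\Sha}{{\rm Sha}}

\begin{document}

\title[Big Heegner points in rank three]{An exceptional zero formula for big Heegner points\\ in rank three}
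\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the leading term of Howard's big Heegner point at the exceptional prime attached to an elliptic curve of rank two, over imaginary quadratic fields in which the rank rises to three. The non-degeneracy of $p$-adic heights which this requires is not assumed. We deduce it, for all but two fields, from a transcendence theorem for the Tate theta function.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $p\geq 5$ be a prime, and let $E/\bQ$ be an elliptic curve of conductor $Np$ with split multiplicative reduction at $p$. Write $q$ for its Tate period and $V$ for its rational $p$-adic Tate module. Fix an embedding $\overline\bQ\subset\overline\bQ_p$. The branch $\log_q$ of the logarithm which vanishes at $q$ induces a homomorphism $\log_E$ on $E(\bQ_p)=\bQ_p^\times/q^\bZ$. Let $\mathbf f\in\mathbb I[[q]]$ be the Hida family through the newform of $E$, and let $\mathbf T^\dagger$ be its self-dual Galois representation.

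Let $K$ be an imaginary quadratic field in which $p=\pp\ppb$ splits, with $\pp$ given by our embedding, and which satisfies Assumptions~\ref{ass} below. Howard \cite{How} attached to these data a class $\fZ_\infty\in H^1_{\rm Iw}(K_\infty,\mathbf T^\dagger)$ over the anticyclotomic $\bZ_p$-extension. Near the point corresponding to $E$ it depends on two variables, the weight variable $x=\pm(k-2)/2$ and an anticyclotomic variable $t$. Denote by $\fZ_\wt$ its restriction to $t=0$, which is the big Heegner point over $K$. Denote by $\fZ_\ac$ its restriction to $x=0$, which is the class of the Heegner points of $p$-power conductor on $E$.

Castella \cite{Cas18} proved that, locally at $\pp$, the class $\fZ_\ac$ vanishes at $t=0$ and that its derivative is the Heegner point in $E(K)$ multiplied by
\[
\sL:=\frac{\log_p q}{\ord_p q}-\frac{\log_p\varpi}{\ord_p\varpi}.
\]
Here $\varpi=\pi/\overline\pi$ for a generator $\pi$ of a power of $\pp$. One has $\sL\neq0$, because $q$ is transcendental \cite{BDGP}.

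If $E(K)$ has rank greater than one, the Heegner point is torsion and this formula reads $0=0$. The conjectures of Bertolini--Darmon \cite{BD} describe what should happen next. In the first new case, where $E(\bQ)$ has rank two and $E(K)$ has rank three, $\fZ_\ac$ should have a double zero, with leading term built from anticyclotomic heights. The obstacle is that these heights might be degenerate. Exact orders of vanishing in higher rank have been obtained under a non-degeneracy hypothesis (see \cite{AC} and \cite{Sano}), and the general non-vanishing theorems for $p$-adic heights in \cite{Ber} and \cite{BuDi} require complex multiplication.

In this paper we remove that obstacle in rank three. Let $P_1,P_2$ be a basis of $E(\bQ)\otimes\bQ$, let $Q$ span the minus part of $E(K)\otimes\bQ$, and set
\[
R:=\log_E(P_1)P_2-\log_E(P_2)P_1,\qquad
S:=\langle P_1,Q\rangle_\ac\,P_2-\langle P_2,Q\rangle_\ac\,P_1,
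\]
where $\langle\,,\rangle_\ac$ is the anticyclotomic height, normalized as in \S\ref{sec:selmer}. If $\fZ_\wt$ is divisible by $x^2$, we write $\fZ_\wt''\in H^1(K,V)$ for the value of $x^{-2}\fZ_\wt$ at $x=0$. The class $\fZ''_\ac$ is defined in the same way.

\begin{mainthm}
Suppose that $E(\bQ)$ has rank two. With at most two exceptions, every field $K$ as above for which $E(K)$ has rank three has the following properties.
\begin{enumerate}
\item The anticyclotomic height on the extended Mordell--Weil group of $E/K$, which has rank five, has the largest possible rank, namely four.
\item If $\Sha(E/K)[p^\infty]$ is finite, then $\fZ_\wt$ and $\fZ_\ac$ vanish to order at least two, and for some $c\in\bQ_p$
\[
\fZ''_\wt=c\cdot\log_E(Q)\,R,\qquad \fZ''_\wt+\fZ''_\ac=c\cdot\sL\cdot S.
\]
In particular, $\log_E(Q)\log_E(\fZ''_\ac)=-\sL\cdot\langle\fZ''_\wt,Q\rangle_\ac$.
\item Assume the Heegner point main conjecture \eqref{MC} at the trivial character. Then $\fZ_\ac$ vanishes to order exactly two if and only if $\Sha(E/K)[p^\infty]$ is finite. In that case $c\neq0$, and $\fZ_\wt$ also vanishes to order exactly two.
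\end{enumerate}
\end{mainthm}

This is Theorem~\ref{main} below. Parts (1) and (2) use no main conjecture.

\begin{intro-rem}
The main conjecture in (3) is a theorem of Castella \cite{Cas24} under hypotheses recalled in \S\ref{sec:HP}. If the twist of $E$ by $K$ has analytic rank one, then (3) becomes a criterion for the finiteness of $\Sha(E/\bQ)[p^\infty]$. It is a rank two analogue of Kolyvagin's theorem together with its $p$-converse. For other constructions of Selmer classes in rank two, see \cite{CH} and \cite{DF}.
\end{intro-rem}

\begin{intro-rem}
At a good ordinary prime, $S$ spans the line of universal norms studied by Mazur--Rubin \cite{MR}. Here that line is displaced by a multiple of $R$. The two-variable leading term \eqref{v} has the Pfaffian shape predicted by Disegni \cite{Dis}. The last assertion of (3) implies Howard's conjecture \cite[Conj.~3.4.1]{How} that $\fZ_\wt$ is not torsion, in cases where its value at $E$ gives no information.
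\end{intro-rem}

\begin{intro-rem}
The theorem falls short of the conjectures of \cite{BD} in three ways. It treats only rank three, it allows two exceptional fields, and it does not evaluate $c$. It also does not prove the non-degeneracy of cyclotomic heights. See Remark~\ref{limit} for the point at which the method stops.
\end{intro-rem}

The proof has two parts. In the first, we study the Selmer complex over $\bQ_p[[x,t]]$, as Venerucci \cite{Ven} did in rank one. The leading term of $\fZ_\infty$ is killed by a $5\times5$ matrix of heights. The rows of the two Tate periods can be written down, and everything then depends on the single number $\langle R,Q\rangle_\ac$.

In the second part we show that this number vanishes for at most two fields. Three such fields would give three independent points $Q_j$ whose local heights against $E(\bQ)$ are proportional to $\log_E$. The translates of the Tate theta function by the points $\sum m_jQ_j$ would then, after normalization, take algebraic values on a subgroup of $E(\bQ)$ of rank two. There are $D^3$ such translates with $1\leq m_j\leq D$, and only $D^2$ points of comparable height. Theorem~\ref{trans} turns this surplus into a contradiction. The argument follows the proof of the six exponentials theorem, combined with Baker's extrapolation and with transversal derivatives as in \cite{Wal}. For another recent use of transcendence in this subject, see \cite{BSW}.

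\section{Preliminaries}

For the material in this section we refer to \cite{MT}, \cite{MTT}, \cite[Ch.~VI]{Sil} and \cite{Nek06}.

\subsection{The Poincar\'e biextension}\label{sec:biext}

Fix a Weierstrass equation for $E$, with coordinates $X$ and $Y$. Let $\cP$ be the Poincar\'e biextension of $E\times E$ by $\Gm$. Its partial group laws $+_1$ and $+_2$ add the first and the second coordinates, respectively. We normalize $\cP$ so that it carries a rational function $\Theta$, defined over $\bQ$, such that $\Theta(\alpha\xi)=\alpha\Theta(\xi)$ for $\alpha\in\Gm$ and whose divisor is the pullback of
\[
\{(A,B):A+B=O\}-\{A=O\}-\{B=O\}.
\]

Let $F$ be a number field. The symbol $(\gamma_w)$ will denote a family of non-negative constants, indexed by the places of $F$ and almost all zero, which we may enlarge from one line to the next. For each $w$ there is a N\'eron function $g_w$ on $E(\overline F_w)\smallsetminus\{O\}$ with
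\begin{gather}
\bigl|g_w(A)-\tfrac12\log^+|X(A)|_w\bigr|\leq\gamma_w,\label{neron1}\\
\bigl|g_w(A+B)+g_w(A-B)-2g_w(A)-2g_w(B)+\log|X(A)-X(B)|_w\bigr|\leq\gamma_w.\label{neron2}
\end{gather}
There is also a canonical norm $\|\cdot\|_w$ on $\cP(\overline F_w)$. It is multiplicative for both group laws, and for almost all $w$ it equals $1$ on integral points. With the additive constant in $g_w$ suitably chosen, every $\xi$ above $(A,B)$ satisfies
\begin{equation}\label{neron3}
\log|\Theta(\xi)|_w=\log\|\xi\|_w+g_w(A)+g_w(B)-g_w(A+B).
\end{equation}

Let $E_1(\bQ_p)$ be the group of points with Tate parameter in $1+p\bZ_p$, and set
\[
\theta(u):=(1-u)\prod_{n\geq1}\frac{(1-q^nu)(1-q^n/u)}{(1-q^n)^2}.
\]
Above $E_1(\bQ_p)\times E_1(\bQ_p)$ the biextension has an analytic trivialization $\rho$ with values in $\bQ_p^\times$. It is multiplicative for both laws, and $\rho(\alpha\xi)=\alpha\rho(\xi)$. There is a constant $\Omega\in\bQ_p^\times$ such that
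\begin{equation}\label{tate}
\Theta(\xi)=\Omega\cdot\rho(\xi)\cdot\frac{\theta(uv)}{\theta(u)\theta(v)}
\end{equation}
whenever $\xi$ lies above the pair with Tate parameters $(u,v)$.

\subsection{Anticyclotomic heights}

Let $K$ be any imaginary quadratic field in which $p$ splits, and let $\tau$ be its non-trivial automorphism. Let $\lambda:\mathbb A_K^\times/K^\times\to\bQ_p$ be the continuous homomorphism with $\lambda\circ\tau=-\lambda$ and $\lambda_\pp=\log_p$ on units. Identifying both completions above $p$ with $\bQ_p$, we have
\[
\lambda_\pp(u)=-\lambda_\ppb(u)=\log_pu-\frac{\log_p\varpi}{\ord_p\varpi}\,\ord_pu.
\]
If $v\nmid p$ has uniformizer $\pi_v$ and $v^h=(\alpha)$, then $h\lambda_v(\pi_v)=-\log_p(\alpha/\overline\alpha)$.

Let $h_\lambda$ be the Mazur--Tate height on $E(K)\otimes\bQ_p$ attached to $\lambda$ and $\rho$. If $A,B\in E(K)$ lie in $E_1$ at both primes above $p$, and $\xi\in\cP(K)$ lies above $(A,B)$, then
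\begin{equation}\label{MTheight}
h_\lambda(A,B)=\lambda_\pp(\rho(\xi))-\lambda_\pp(\rho(\tau\xi))+\sum_{v\nmid p\infty}n_v\lambda_v(\pi_v),
\end{equation}
where the numbers $n_v\in\bQ$ are defined by $\|\xi\|_v=|\pi_v|_v^{n_v}$.

\begin{lem}\label{lift}
Let $P\in E(\bQ)$ and $Q\in E(K)^{\tau=-1}$ lie in $E_1(\bQ_p)$. For every sufficiently divisible $n\geq1$, there is a point $\xi\in\cP(K)$ above $(P,2nQ)$ with $\log_p\rho(\xi)=n\,h_\lambda(P,Q)$.
\end{lem}

\begin{proof}
Choose $\xi_0\in\cP(K)$ above $(P,Q)$. Then $\xi_1:=\xi_0-_2\tau\xi_0$ lies above $(P,2Q)$. By \eqref{MTheight} and the description of $\lambda$, the difference $h_\lambda(P,Q)-\log_p\rho(\xi_1)$ equals $\frac1n\log_p\alpha$ with $\alpha\in K^\times$, for all sufficiently divisible $n$. Take the $n$-th multiple of $\xi_1$ for the law $+_2$, and multiply it by $\alpha$.
\end{proof}

\subsection{Selmer complexes}\label{sec:selmer}

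Whenever the Hida family is involved, we impose the conditions of \cite{Cas18}.

\begin{ass}\label{ass}
\begin{enumerate}
\item $p$ splits in $K$ and does not divide its class number;
\item there is an ideal $\mathfrak N\subset\mathcal O_K$ with $\mathcal O_K/\mathfrak N\simeq\bZ/N\bZ$;
\item $E[p]$ is irreducible, and is ramified at each prime dividing both $N$ and the discriminant of $K$.
\end{enumerate}
\end{ass}

Put $\Gamma={\rm Gal}(K_\infty/K)$, and let $\cR$ be the completed local ring of $\mathbb I[[\Gamma]]$ at the point given by $E$ and the trivial character. Since $\mathbb I$ is \'etale over weight space at that point, $\cR=\bQ_p[[x,t]]$. Here $x=\pm(k-2)/2$, and the tautological character of $\Gamma$ is $\exp(\pm t\lambda)$. The two signs will be fixed in Proposition~\ref{heights}.

Consider the Selmer complex of $\mathbf T^\dagger\otimes_{\mathbb I}\mathbb I[[\Gamma]]$ over $K$, with ramification allowed at $Np$ and with Greenberg's local conditions at $p$. No condition is needed at $v\mid N$, because $\mathbf R\Gamma(K_v,V)=0$. The complex is perfect, and its formation commutes with specialization. Let $C$ be its base change to $\cR$.

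The closed fibre of $C$ has cohomology groups $\tH^1$ and $\tH^2$, which are dual to each other, and no others. For $v\mid p$ there is a map
\[
u_v:\tH^1\longrightarrow H^1(K_v,\bQ_p(1))=\widehat{\bQ_p^\times}\otimes\bQ_p,
\]
and there is a decomposition
\[
\tH^1={\rm Sel}(K,V)\oplus\bQ_p\,q_\pp\oplus\bQ_p\,q_\ppb .
\]
It is normalized as follows. The element $u_v(q_v)$ is $q\otimes(\ord_pq)^{-1}$, and $u_w(q_v)=0$ for $w\neq v$. For $y\in{\rm Sel}(K,V)$, the element $u_v(y)$ has valuation zero and lifts ${\rm loc}_v(y)$. The \emph{extended Mordell--Weil group} is the subspace spanned by $E(K)$, $q_\pp$ and $q_\ppb$. It is all of $\tH^1$ exactly when $\Sha(E/K)[p^\infty]$ is finite.

Since $\cR$ is local, $C$ is represented by a complex
\begin{equation}\label{Phi}
\cR\otimes\tH^1\xrightarrow{\ \Phi\ }\cR\otimes\tH^2
\end{equation}
in degrees $1$ and $2$, with $\Phi(0,0)=0$. The linear part $\Phi_1$ of $\Phi$ defines two pairings on $\tH^1$ by
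\[
\tfrac12\Phi_1(y)(y')=x\langle y,y'\rangle_\wt+t\langle y,y'\rangle_\ac .
\]
Up to the factor $\pm\frac12$, these are Nekov\'a\v r's Bockstein pairings. Set $q^\pm:=q_\pp\pm q_\ppb$.

\begin{prop}[Nekov\'a\v r, Venerucci]\label{heights}
For a suitable choice of the signs of $x$ and $t$, the following hold.
\begin{enumerate}
\item $\langle\,,\rangle_\wt$ is alternating, and the two eigenspaces of $\tau$ are orthogonal for it.
\item $\langle\,,\rangle_\ac$ is symmetric, and each eigenspace of $\tau$ is isotropic for it.
\item If $\tau y=\pm y$, then $\langle q^\pm,y\rangle_\wt=\log_q(u_\pp(y))$ and $\langle q^\mp,y\rangle_\ac=\lambda_\pp(u_\pp(y))$.
\item If $y,y'\in E(K)\otimes\bQ_p$ and $y$ is locally trivial above $p$, then $\langle y,y'\rangle_\ac=\pm\frac12h_\lambda(y,y')$.
\end{enumerate}
\end{prop}

\begin{proof}
The symmetry properties are proved in \cite[Ch.~10--11]{Nek06}; see also \cite[\S4]{Ven}. The assertions about $\tau$ hold because $\tau$ fixes the weight deformation and changes the sign of $\lambda$.

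Part (4) is the comparison with the classical heights; see \cite[\S\S11.3--11.4]{Nek06} and \cite{Nek93}. For such $y$ the height does not depend on the splitting chosen at $p$.

For (3), recall that $q_v$ comes from $H^0(K_v,V^-)$, where $V^-=\bQ_p$ is the unramified quotient of $V$. Suppose that $V^-$ deforms by $\psi_v\in H^1(K_v,\bQ_p)$. Then the Bockstein of $q_v$ is the image of $\psi_v$ in $\tH^2$. By local class field theory its pairing with $y$ is $\psi_v(u_v(y))$, up to a universal sign. In the direction $t$ we have $\psi_v=\pm\lambda_v$. In the direction $x$, the character $\psi_v$ equals $\pm\log_p$ on units and kills $q$ by \cite{GS}, so it is $\pm\log_q$. Since $u_\ppb(y)=\pm u_\pp(y)$ when $\tau y=\pm y$, the contributions of the two primes are equal, and (3) follows.
\end{proof}

\section{A transcendence theorem}

The goal of this section is the following result.

\begin{thm}\label{trans}
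Let $F\subset\bQ_p$ be a number field. Let $P_1,P_2$ and $Q_1,Q_2,Q_3$ be two families of points of $E(F)\cap E_1(\bQ_p)$, each linearly independent over $\bZ$. Let $\xi_{ij}\in\cP(F)$ lie above $(P_i,Q_j)$. Then the matrix
\[
\bigl(\ \log_E P_i\quad\log_p\rho(\xi_{i1})\quad\log_p\rho(\xi_{i2})\quad\log_p\rho(\xi_{i3})\ \bigr)_{i=1,2}
\]
has rank two.
\end{thm}

We argue by contradiction. The numbers $z_i:=\log_EP_i$ are non-zero, so we suppose that $\log_p\rho(\xi_{ij})=\kappa_jz_i$ for some $\kappa_j\in\bQ_p$.

Multiplying each $\xi_{ij}$ by a power of $p$, we may assume that $\rho(\xi_{ij})$ is a unit. Next replace each $Q_j$ by $(p-1)p^nQ_j$ with $n$ large, replace each $P_i$ by $pP_i$, and replace the $\xi_{ij}$ by the corresponding multiples. We then have
\[
\kappa_j\in\bZ_p,\qquad z_i\in p^2\bZ_p,\qquad\rho(\xi_{ij})=\exp(\kappa_jz_i).
\]
From now on, implied constants and the $\gamma_w$ depend only on these data.

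\subsection{Translates of the theta function}

Let $a\in\bZ^2_{>0}$ and $m\in\bZ_{>0}^3$, and write $|\cdot|$ for the sum of the entries of a vector. Put
\[
P_a=\sum a_iP_i,\qquad z_a=\sum a_iz_i,\qquad Q_m=\sum m_jQ_j,\qquad\kappa_m=\sum m_j\kappa_j.
\]
The points $P_a$ and $Q_m$ are non-zero, and the $z_a$ are pairwise distinct. The two group laws produce from the $\xi_{ij}$ a point $\xi(a,m)\in\cP(F)$ above $(P_a,Q_m)$, and $\rho(\xi(a,m))=\exp(\kappa_mz_a)$.

Let $v_m$ be the Tate parameter of $Q_m$, and define
\[
\vartheta_m(z):=\Omega\cdot e^{\kappa_mz}\,\theta(e^zv_m)/\theta(v_m).
\]
This function is analytic on $|z|_p\leq p^{-1}$. Write $\|\cdot\|_r$ for the supremum norm on $|z|_p\leq r$. For a point $A\in E_1(\bQ_p)$ with parameter $u$, we have $-\log|\theta(u)|_p=\frac12\log|X(A)|_p+O(1)$. The numbers $X(P_a)$ and $X(Q_m)$ have logarithmic heights $O(|a|^2)$ and $O(|m|^2)$. Hence
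\begin{equation}\label{sup}
\log\|\vartheta_m\|_{1/p}\leq O(|m|^2),\qquad-\log|\theta(e^{z_a})|_p=O(|a|^2).
\end{equation}

By \eqref{tate}, the value $\vartheta_m(z_a)/\theta(e^{z_a})=\Theta(\xi(a,m))$ is algebraic. The derivatives need not be, so we introduce an algebraic substitute for the Taylor expansion.

Let $A(T)$ be the point of $E$ near $O$ with local parameter $T=-X/Y$. For each $j$, choose a rational section $\eta_j$ of $\cP$ over $E\times\{Q_j\}$, defined over $F$, which is regular at $O$ and sends $O$ to the identity. Combining the points $\eta_j(A(T))$ with coefficients $m_j$ under $+_2$ gives a point $\eta(T,m)$ above $(A(T),Q_m)$. Define
\[
G_{a,m}(T):=\Bigl(1-\frac{X(P_a)}{X(A(T))}\Bigr)\cdot\Theta\bigl(\xi(a,m)+_1\eta(T,m)\bigr)\in F[[T]].
\]
Let $e_a$ and $d_m$ be the least positive integers such that $e_aX(P_a)$ and $d_mX(Q_m)$ are integral. Then $\log e_a=O(|a|^2)$ and $\log d_m=O(|m|^2)$.

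\begin{lem}\label{size}
For every place $w$ of $F$, the coefficient of $T^s$ in $e_ad_mG_{a,m}$ has $w$-adic absolute value at most $\exp\bigl(\gamma_w((|a|+|m|)^2+s)\bigr)$.
\end{lem}

\begin{proof}
Choose radii $r_w\leq1$, almost all equal to $1$, with the following properties on the disc $|T|_w<r_w$. The maps $A(T)$ and $\eta_j(A(T))$ are analytic, $|X(A(T))|_w\geq1$, and $\bigl|\log\|\eta_j(A(T))\|_w\bigr|\leq\gamma_w$. This is possible because, away from finitely many primes, $\eta_j$ extends to a neighbourhood of the zero section of an integral model.

On this disc, the second factor of $G_{a,m}$ has at most a simple pole, where $A(T)=-P_a$. The first factor vanishes there. So $G_{a,m}$ is analytic on the disc.

Write $A=A(T)$. By \eqref{neron1} we have $g_w\geq-\gamma_w$ and $2g_w(A)-\log|X(A)|_w\leq\gamma_w$. Thus \eqref{neron2} gives
\[
\log\Bigl|1-\frac{X(P_a)}{X(A)}\Bigr|_w+g_w(P_a+A)\leq2g_w(P_a)+\gamma_w.
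\]
By multiplicativity, $\log\|\xi(a,m)+_1\eta(T,m)\|_w\leq\gamma_w|a||m|$. Substituting in \eqref{neron3}, we find
\[
\log|G_{a,m}(T)|_w\leq2g_w(P_a)+g_w(Q_m)+\gamma_w|a||m|.
\]
This holds away from finitely many $T$, and hence on the whole disc. At a finite place, $\log|e_ad_m|_w+2g_w(P_a)+g_w(Q_m)\leq\gamma_w$ by \eqref{neron1}. At an infinite place the same sum is $O(|a|^2+|m|^2)$. The lemma now follows from Cauchy's inequality.
\end{proof}

The point of the lemma is that $s$ is added to $(|a|+|m|)^2$ and does not multiply it. The first factor of $G_{a,m}$ plays the role of the Baker--Coates device in the theory of elliptic logarithms.

\subsection{The auxiliary function}

Let $D$ be a large integer, and let $\beta_m$ be integers indexed by $m\in[1,D]^3$. For $\mu\in\bZ_{\geq0}^3$ write $m^\mu=\prod m_j^{\mu_j}$, and set
\[
\Psi_\mu(z):=\sum_m\beta_md_m\,m^\mu\,\vartheta_m(z),\qquad
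H_{a,\mu}(T):=e_a\sum_m\beta_md_m\,m^\mu\,G_{a,m}(T).
\]

Let $z(T):=\log_EA(T)$, a power series of order exactly one. Let
\[
\phi_j(T):=\log\rho(\eta_j(A(T)))-\kappa_jz(T)\in T\bQ_p[[T]].
\]
By \eqref{tate},
\[
e_aG_{a,m}(T)=U_a(T)\cdot\exp\Bigl(\sum_jm_j\phi_j(T)\Bigr)\cdot\vartheta_m(z_a+z(T)),
\]
where $U_a\in\bQ_p[[T]]$ does not depend on $m$ and $U_a(0)=e_a/\theta(e^{z_a})$. Therefore
\begin{equation}\label{compare}
H_{a,\mu}(T)=U_a(T)\sum_{\nu\in\bZ^3_{\geq0}}\frac{\phi(T)^\nu}{\nu!}\,\Psi_{\mu+\nu}(z_a+z(T)).
\end{equation}
The inverse relation has the same form, with $U_a^{-1}$ and $-\phi$ in place of $U_a$ and $\phi$. It follows that
\[
{\rm mult}(a):=\min_\mu\bigl(|\mu|+\ord_{T=0}H_{a,\mu}\bigr)=\min_\mu\bigl(|\mu|+\ord_{z=z_a}\Psi_\mu\bigr).
\]
For $0\leq j\leq60$, put
\[
D_j:=D^{1+j/20},\qquad M_j:=2^{-j}D^{1/5}.
\]

\begin{lem}\label{siegel}
For $D$ large, there are integers $\beta_m$, not all zero, with $\log|\beta_m|\leq O(D^2)$ and ${\rm mult}(a)\geq M_0$ for all $a\in[1,D]^2$.
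\end{lem}

\begin{proof}
We must make the coefficient of $T^s$ in $H_{a,\mu}$ vanish whenever $|\mu|+s<M_0$. Clear denominators and expand in an integral basis of $F$. This gives $O(D^2M_0^4)=O(D^{14/5})$ linear equations over $\bZ$ in $D^3$ unknowns. By Lemma~\ref{size}, their coefficients are at most $\exp O(D^2)$. Siegel's lemma gives the result.
\end{proof}

\begin{prop}\label{extra}
With these $\beta_m$ and $D$ large, we have ${\rm mult}(a)\geq M_j$ for all $0\leq j\leq60$ and all $a\in[1,D_j]^2$.
\end{prop}

\begin{proof}
The case $j=0$ is Lemma~\ref{siegel}. Assume the assertion for some $j<60$. If $|\mu|<M_{j+1}$, then $\Psi_\mu$ vanishes to order at least $M_{j+1}$ at $\lfloor D_j\rfloor^2$ distinct points of the disc $|z|_p\leq p^{-2}$. The Schwarz lemma and \eqref{sup} give
\begin{equation}\label{schwarz}
\log\|\Psi_\mu\|_{1/p^2}\leq-\lfloor D_j\rfloor^2M_{j+1}\log p+O(D^2)\qquad(|\mu|<M_{j+1}).
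\end{equation}

Suppose that $n:={\rm mult}(a)<M_{j+1}$ for some $a\in[1,D_{j+1}]^2$. Choose $\mu$ and $s$ with $|\mu|+s=n$ such that the coefficient $\alpha\in F$ of $T^s$ in $H_{a,\mu}$ is non-zero. In \eqref{compare}, each $\Psi_{\mu+\nu}$ has order at least $s-|\nu|$ at $z_a$. Hence
\[
\alpha=U_a(0)\sum_{|\nu|\leq s}\frac{\phi'(0)^\nu}{\nu!}\,z'(0)^{s-|\nu|}\,\frac{\Psi_{\mu+\nu}^{(s-|\nu|)}(z_a)}{(s-|\nu|)!}.
\]
Here $|\mu+\nu|\leq n<M_{j+1}$. By \eqref{sup}, \eqref{schwarz} and Cauchy's inequality,
\[
\log|\alpha|_p\leq-\lfloor D_j\rfloor^2M_{j+1}\log p+O(D_{j+1}^2).
\]

On the other hand, Lemma~\ref{size} gives $\log|\alpha|_w\leq\gamma_wD_{j+1}^2$ for every $w$. The product formula then gives $-\log|\alpha|_p\leq O(D_{j+1}^2)$. The two bounds imply $D_j^2D^{1/5}=O(D_j^2D^{1/10})$, which is false for large $D$.
\end{proof}

Taking $j=60$ and $a=(n,1)$, we obtain
\begin{equation}\label{zeros}
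\sum_m\beta_md_m\,\Theta\bigl(\xi((n,1),m)\bigr)=0\qquad(1\leq n\leq D^4).
\end{equation}

\subsection{A zero estimate}

\begin{proof}[Proof of Theorem~\ref{trans}]
Let $\mathcal G$ be the fibre product over $E$ of the three groups $\cP|_{E\times\{Q_j\}}$. It is an extension of $E$ by $\Gm^3$, and it contains the points $\xi_i:=(\xi_{i1},\xi_{i2},\xi_{i3})$. Its pushout by the character $m$ of $\Gm^3$ is $\cP|_{E\times\{Q_m\}}$. Pulling back $\Theta$ gives a rational function $f_m$ on $\mathcal G$. The torus acts on $f_m$ through $m$, and the divisor of $f_m$ is the pullback of $(-Q_m)-(O)$.

The multiples of $\xi_1$ are Zariski dense in $\mathcal G$. Indeed, their closure maps onto $E$. If it were a proper subgroup, its intersection with $\Gm^3$ would be killed by some character $m\neq0$ in $\bZ^3$. The pushout by $m$ would then split, so that $\sum m_jQ_j=O$, contrary to hypothesis. Consequently, the only rational functions on $\mathcal G$ fixed by translation by $\xi_1$ are the constants.

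Let $\mathcal M$ be the set of $m$ with $\beta_m\neq0$, and let $L\leq D^3$ be its cardinality. Consider the Casorati determinant
\[
\Delta(g):=\det\bigl(f_m(g+i\xi_1)\bigr)_{0\leq i<L,\ m\in\mathcal M}.
\]
If $\Delta$ were zero, some row would lie in the span of the earlier rows over the function field. That span would be a proper subspace stable under translation by $\xi_1$, so its reduced echelon basis would have constant entries. This would give a linear relation with constant coefficients among the $f_m$. But they belong to distinct characters of the torus. Hence $\Delta\neq0$.

The quotient $\Delta/\prod_{m\in\mathcal M}f_m$ is a function on $E$. So the divisor of $\Delta$ is the pullback of a divisor of degree zero on $E$. The $i$-th row has only a simple pole, above $-iP_1$. Thus the zeros of $\Delta$ lie above at most $L$ points of $E$.

By \eqref{zeros}, however, $\Delta$ vanishes at $n\xi_1+\xi_2$ for $1\leq n\leq D^4-L+1$, and these points have distinct images in $E$. For large $D$ this is a contradiction.
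\end{proof}

\begin{cor}\label{two}
Let $P_1,P_2\in E(\bQ)$ be independent, and put $R=\log_E(P_1)P_2-\log_E(P_2)P_1$. There are at most two imaginary quadratic fields $K$, with $p$ split, such that $h_\lambda(R,Q)=0$ for some $Q\in E(K)^{\tau=-1}$ of infinite order.
\end{cor}

\begin{proof}Suppose that $(K_j,Q_j)$ are three such pairs, with distinct fields and with heights $h_j$. The compositum $F$ of the $K_j$ is contained in $\bQ_p$. The $Q_j$ belong to distinct characters of ${\rm Gal}(F/\bQ)$, so they are independent. Passing to multiples, we may assume that all five points lie in $E_1(\bQ_p)$.

For a suitable $n$, Lemma~\ref{lift} gives points $\xi_{ij}\in\cP(F)$ above $(P_i,2nQ_j)$ with $\log_p\rho(\xi_{ij})=n\,h_j(P_i,Q_j)$. The equality $h_j(R,Q_j)=0$ says that the column $(h_j(P_i,Q_j))_i$ is proportional to $(\log_EP_i)_i$. The matrix of Theorem~\ref{trans} then has rank one, which is impossible.
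\end{proof}

\section{Main result}

We now combine Corollary~\ref{two} with the complex \eqref{Phi}. Assumptions~\ref{ass} are in force throughout.

\subsection{Big Heegner points}\label{sec:HP}

Howard's class $\fZ_\infty$ is unramified outside $Np$ and satisfies Greenberg's condition at $\pp$ and $\ppb$; see \cite[Prop.~2.4.5, \S3.3]{How} and \cite[\S3.1]{Cas18}. It therefore lifts to an element
\[
\widetilde\fZ\in H^1(C)=\ker\Phi\subset\cR\otimes\tH^1 .
\]

Setting $t=0$ or $x=0$ and forgetting the local conditions, we recover $\fZ_\wt$ and $\fZ_\ac$. They lie in Galois cohomology groups over $\bQ_p[[x]]$ and $\bQ_p[[t]]$. These groups are torsion-free because $V^{G_K}=0$, so the derivatives in the Introduction are well defined.

Put $\Lambda=\bZ_p[[\Gamma]]$. Let $\mathfrak S$ be the inverse limit of the $p$-adic Selmer groups of $E$ over the layers of $K_\infty$. Let $\mathfrak X$ be the Pontryagin dual of ${\rm Sel}_{p^\infty}(E/K_\infty)$. A subscript $t$ will denote base change from $\Lambda$ to $\bQ_p[[t]]$. The comparison between Selmer complexes and Selmer groups (see \cite[\S\S8.9, 9.6]{Nek06}) gives $\mathfrak S_t=\ker\Phi(0,t)$ and, up to the involution $t\mapsto-t$, an exact sequence
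\begin{equation}\label{X}
0\longrightarrow\mathfrak X_t\longrightarrow{\rm coker}\,\Phi(0,t)\longrightarrow\bQ_p^2\longrightarrow0.
\end{equation}
The last map is reduction modulo $t$, followed by pairing with $q_\pp$ and $q_\ppb$.

At a split multiplicative prime, the Heegner point main conjecture is formulated with the Heegner class divided by $\gamma-1$, for a generator $\gamma$ of $\Gamma$. It asserts that $\mathfrak S$ and $\mathfrak X$ have rank one, and that the characteristic ideal of $\mathfrak X_{\rm tors}$ is the square of that of the quotient of $\mathfrak S$ by the divided class. We need only its localization at the trivial character:
\begin{equation}\label{MC}\tag{MC}
{\rm rank}\,\mathfrak S_t={\rm rank}\,\mathfrak X_t=1,\qquad
{\rm length}\,(\mathfrak X_t)_{\rm tors}=2\bigl({\rm length}(\mathfrak S_t/\fZ_\ac)-1\bigr).
\end{equation}
The conjecture is proved in \cite{Cas24} when, in addition to Assumptions~\ref{ass}:
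\begin{itemize}
\item $E(\bQ_p)[p]=0$;
\item $2$ splits in $K$ or divides $N$ exactly;
\item $E$ has non-split multiplicative reduction at every prime $\ell\,\|\,N$ which does not split in $K$, and $E[p]$ is ramified at one such prime at least.
\end{itemize}

\subsection{Exceptional zero formula}

\begin{thm}\label{main}
Suppose that $E(\bQ)$ has rank two and $E(K)$ has rank three, and let $P_1,P_2,Q,R,S$ be as in the Introduction. Suppose that $K$ is not one of the at most two fields of Corollary~\ref{two}.
\begin{enumerate}
\item The pairing $\langle\,,\rangle_\ac$ has rank four on the extended Mordell--Weil group.
\item If $\Sha(E/K)[p^\infty]$ is finite, then $x^2$ divides $\fZ_\wt$ and $t^2$ divides $\fZ_\ac$. Moreover, there is $c\in\bQ_p$ with
\[
\fZ''_\wt=c\log_E(Q)R,\qquad\fZ''_\ac=c\bigl(\sL\cdot S-\log_E(Q)R\bigr),
\]
and $\log_E(Q)\log_E(\fZ''_\ac)=-\sL\cdot\langle\fZ''_\wt,Q\rangle_\ac$.
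\item Assume \eqref{MC}. If $\Sha(E/K)[p^\infty]$ is finite, then $c$, $\fZ''_\wt$ and $\fZ''_\ac$ are all non-zero. If it is infinite, then $t^3$ divides $\fZ_\ac$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $P_0=P_1/\log_E(P_1)$ and $Q_0=Q/\log_E(Q)$. Then $(q^+,P_0,R,q^-,Q_0)$ is a basis of the extended Mordell--Weil group. The first three vectors are fixed by $\tau$, and the last two change sign. The vector $R$ is locally trivial at both primes above $p$, since $\log_ER=0$ and $\tau R=R$. Set
\[
a=\langle P_0,Q_0\rangle_\ac,\qquad b=\langle R,Q_0\rangle_\ac,\qquad\omega=\langle P_0,R\rangle_\wt .
\]
Corollary~\ref{two} and Proposition~\ref{heights}(4) show that
\[
b\neq0.
\]
Proposition~\ref{heights} determines all the other pairings. In the above basis, the matrix of $x\langle\,,\rangle_\wt+t\langle\,,\rangle_\ac$ is
\[
\mathbf M(x,t)=\begin{pmatrix}
0&x&0&\sL t&t\\
-x&0&\omega x&t&at\\
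0&-\omega x&0&0&bt\\
\sL t&t&0&0&x\\
t&at&bt&-x&0
\end{pmatrix},
\]
with rows indexed by the first argument.

The pairing of $(P_0,R)$ against $(q^-,Q_0)$ in $\mathbf M(0,1)$ has determinant $b$. Since the two eigenspaces are isotropic, $\mathbf M(0,1)$ has rank four. This proves (1).

Suppose now that $\Sha(E/K)[p^\infty]$ is finite, so that $\mathbf M$ is the matrix of $\frac12\Phi_1$. Consider the vector
\begin{equation}\label{v}
\mathbf v:=x^2\,(R+\omega q^+)+xt\,\bigl(\sL\omega\,Q_0-(\omega+b)q^-\bigr)+t^2\,\bigl((\sL a-1)R-\sL b\,P_0+b\,q^+\bigr).
\end{equation}
Its row of coordinates is
\[
\bigl(\omega x^2+bt^2,\ \ -\sL bt^2,\ \ x^2+(\sL a-1)t^2,\ \ -(\omega+b)xt,\ \ \sL\omega xt\bigr),
\]
and multiplying this row by $\mathbf M$ gives zero. By (1), the kernel of $\Phi_1$ over $\bQ_p[x,t]$ has rank one. The second and third coordinates of $\mathbf v$ are coprime, because $\sL b\neq0$. So $\mathbf v$ generates this kernel.

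Since $\Phi\widetilde\fZ=0$, the homogeneous part of $\widetilde\fZ$ of lowest degree is killed by $\Phi_1$. It is therefore a polynomial multiple of $\mathbf v$. Hence there is $c\in\bQ_p$, possibly zero, with
\begin{equation}\label{lead}
\widetilde\fZ\equiv c\log_E(Q)\,\mathbf v\pmod{(x,t)^3}.
\end{equation}

The vectors $x^{-2}\widetilde\fZ(x,0)$ and $t^{-2}\widetilde\fZ(0,t)$ lie in $\ker\Phi(x,0)$ and $\ker\Phi(0,t)$, so they define cohomology classes. This gives the divisibility in (2). Evaluating them at zero and projecting from $\tH^1$ to ${\rm Sel}(K,V)$, we get
\[
\fZ''_\wt=c\log_E(Q)R,\qquad\fZ''_\ac=c\log_E(Q)\bigl(\sL(aR-bP_0)-R\bigr).
\]
Now $P_0\wedge R=P_1\wedge P_2$. Contracting both sides with $\langle\,\cdot\,,Q\rangle_\ac$ gives $\log_E(Q)(aR-bP_0)=S$. Also $\log_ES=-\langle R,Q\rangle_\ac$, so that
\begin{equation}\label{log}
\log_E(\fZ''_\ac)=-c\,\sL\,\langle R,Q\rangle_\ac .
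\end{equation}
This proves (2).

Finally assume \eqref{MC}. Put $n={\rm length}(\mathfrak S_t/\fZ_\ac)$ and $\mathfrak Y={\rm coker}\,\Phi(0,t)$. By \eqref{X}, $\mathfrak Y$ has rank one. The submodule $\mathfrak S_t$ is saturated in $\bQ_p[[t]]\otimes\tH^1$, so $n$ is the order of the vector $\widetilde\fZ(0,t)$ at $t=0$.

Suppose first that $\Sha(E/K)[p^\infty]$ is finite. The map $t^{-1}\Phi(0,t)$ has rank four both generically and modulo $t$. Hence $\mathfrak Y_{\rm tors}$ has length four, and its image in $\tH^2$ is the annihilator of $\mathbf v(0,1)$. Since $\sL b\neq0$, the vector $\mathbf v(0,1)$ is not in the span of $q_\pp$ and $q_\ppb$. Thus $\mathfrak Y_{\rm tors}$ maps onto $\bQ_p^2$ in \eqref{X}, and $(\mathfrak X_t)_{\rm tors}$ has length two. By \eqref{MC} we get $n=2$, and so $c\neq0$ by \eqref{lead}. Then $\fZ''_\wt\neq0$ by (2), and $\fZ''_\ac\neq0$ by \eqref{log}.

Suppose instead that $\Sha(E/K)[p^\infty]$ is infinite. Then $\mathfrak Y/t\mathfrak Y=\tH^2$ has dimension at least six, so $\mathfrak Y_{\rm tors}$ has length at least five. By \eqref{X}, the module $(\mathfrak X_t)_{\rm tors}$ has length at least three. Now \eqref{MC} gives $n\geq3$, which completes the proof.
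\end{proof}

\begin{rem}\label{limit}
To remove the two exceptional fields by this method, one would need Theorem~\ref{trans} with a single point $Q_j$. Already with two points, Lemma~\ref{siegel} has only $D^2$ unknowns and the extrapolation cannot start. That case, with $Q_j=P_j$, would show that $R$ is not in the kernel of the cyclotomic height. It is an elliptic analogue of the $p$-adic four exponentials conjecture, and we have not been able to prove it.
\end{rem}

\end{document}
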